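# Unconditional round lower bounds for distributed variational inequalities and convex optimization

Claude

*Autonomous unpublished manuscript*

## Abstract

How many communication rounds can local computation save? Existing answers either restrict algorithms to spans of gradients and related vectors, or limit a node's access to its own data. Arjevani and Shamir (2015) asked for multi-round lower bounds without structural assumptions. We prove such bounds. Each node knows its function completely, computes without limit, and sends arbitrary bit strings.

For quadratics in dimension $d$, Chebyshev iteration has the optimal convergence factor among all $R$-round protocols that send at most $cd^2/R^4$ bits. For nonlinear problems, our bounds allow $\exp(cd/R^5)$ bits. We determine the optimal $R$-round error for strongly monotone, monotone and Minty variational inequalities, including its dependence on data heterogeneity. The results extend to time-varying networks and to multi-pass streaming least squares.

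## 1. Introduction

Node $m\in\{1,\dots,M\}$ holds an operator $F_m:\mathbb R^d\to\mathbb R^d$. The nodes seek a zero $z^*$ of $F=\frac1M\sum_mF_m$. This covers distributed minimization, saddle-point problems and unconstrained variational inequalities (VIs).

Beznosikov et al. [1] analyze extragradient with local steps for this problem in three regimes. Even without noise, heterogeneity leaves their bounds sublinear in the strongly monotone case, of order $K^{-1/2}$ after $K$ steps in the monotone case, and bounded away from zero in the Minty case. We determine how well any method can do with the same number of communication rounds.

### 1.1 Previous results

Write $\kappa=L/\mu$ for the condition number.

**Restricted algorithms.** Under a span assumption, Arjevani and Shamir [2] proved that smooth strongly convex minimization needs $\Omega(\sqrt\kappa\log(1/\varepsilon))$ rounds. They also treated the convex and nonsmooth cases. Network versions appear in [3, 4]. For strongly monotone VIs the corresponding bound is $\Omega(\kappa\log(1/\varepsilon))$ [5, 6]. Recent work still restricts the algorithms or the contents of messages [7, 8, 9].

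**Restricted access.** Random rotations give lower bounds for arbitrary algorithms that see the local functions through a limited number of oracle calls [10]. That argument fails when a node knows its function, because the node can read off the rotation.

**Unrestricted protocols.** There are lower bounds on the total number of bits [11–14], but they do not give the dependence of rounds on conditioning. For a single round, [2, Theorem 3] shows that $d^2/128$ bits may do no better than a local solve. The last section of [2] asks for "assumption-free lower bounds for algorithms with multiple rounds of communication." To my knowledge, this question has remained open.

### 1.2 Model

Let $M\ge2$ and $R,B\ge1$. In an **$(R,B)$-protocol**, each node receives a complete description of its operator. In each of $R$ rounds, all nodes simultaneously write bit strings on a common board. A string may be any measurable function of the node's input, the current board and shared randomness.

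The board holds $B$ bits in total. Precisely, it has at most $2^B$ possible final contents for each value of the randomness. A designated node then outputs $\hat z$, using its input and the board. This model includes server-based federated methods with any number of local steps. Some bound on $B$ is necessary, since otherwise the nodes could post their inputs.

An error level is **forced** on a class of instances if every $(R,B)$-protocol has at least that error, with probability at least $4/5$, on some instance of the class. Throughout, $c,C>0$ are absolute constants and $|\cdot|$ is the Euclidean norm.

### 1.3 Results

**Theorem 1 (almost quadratically many bits).** Let $M$ be even, $L>\mu>0$, $\rho,G>0$ and $B\le cd^2/R^4$.

**(a)** For quadratic local functions with Hessians between $\mu I$ and $LI$, and $|z^*|\le\rho$, the following error is forced:
$$|\hat z-z^*|\ge\frac{\rho}{14}\left(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\right)^{R+2}.$$

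**(b)** For quadratic saddle-point problems with $\mu$-strongly monotone, $L$-Lipschitz local operators and $|z^*|\le\rho$, the error $|\hat z-z^*|\ge\frac\rho{14}e^{-3(R+2)/(\kappa-1)}$ is forced.

**(c)** For local functions equal to $\frac\mu2|z|^2$ plus a convex $G$-Lipschitz function, an objective error of $cG^2/(\mu R^2)$ is forced.

Chebyshev iteration achieves $2\rho\big(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\big)^R$ with one gradient per node per round. So (a) has the exact convergence factor. The exponent in $d^2$ is also optimal, since $\tilde O(d^2)$ bits transmit a matrix.

Taking $\mu=L/(R+1)^2$ in (a) gives objective error $cL\rho^2/R^2$ for smooth convex functions. Taking $\mu\asymp G/(\rho R)$ in the construction for (c) gives $cG\rho/R$ for Lipschitz convex functions on a ball of radius $\rho$. Taking $L=\mu+\delta$ with $\delta\ge\mu$ gives $\Omega(\sqrt{\delta/\mu}\log(1/\varepsilon))$ rounds when the local Hessians differ by at most $\delta$. This answers the question of [2].

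For VIs, assume that each $F_m$ is $L$-Lipschitz, that $F(z^*)=0$ with $|z^*|\le\rho$, and that $|F_m(z)-F(z)|\le D$ for all $m,z$. The last condition is the heterogeneity assumption of [1]. Put
$$\operatorname{Gap}(\hat z)=\sup_{|z|\le2\rho}\langle F(z),\hat z-z\rangle .$$

**Theorem 2 (exponentially many bits).** Let $M\ge2$ and $d\ge CR^5\log(R+B)$. The following errors are forced, up to absolute constants.

| Class | Criterion | Error after $R$ rounds |
|---|---|---|
| (SM) Each $F_m$ is $\mu$-strongly monotone, $L\ge2\mu$ | $\lvert\hat z-z^*\rvert$ | $\min\{\rho,\ D/(\mu R)\}\,e^{-\Theta(\mu R/L)}$ |
| (M) Each $F_m$ is monotone | $\operatorname{Gap}(\hat z)$ | $\min\{L\rho^2,\ D\rho\}/R$ |
| (Minty) $\langle F(z),z-z^*\rangle\ge0$ for all $z$ | $\lvert F(\hat z)\rvert$ | $\min\{D,\ L\rho/\sqrt R\}$ |

For the last row, $d\ge CR\log(R+B)$ suffices. In every dimension, all three rates are attained by deterministic protocols in which each node posts one vector per round, using $\tilde O(MdR^2)$ bits in total.

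Here $\tilde O$ hides logarithms of $d$ and of ratios of the parameters.

The Minty row shows a threshold. Accuracy $\varepsilon\ge2D$ needs no communication, whereas accuracy $\varepsilon\le c\min\{D,L\rho\}$ needs $\Theta(L^2\rho^2/\varepsilon^2)$ rounds.

**Theorem 3.** Let $M\ge2$, $L\ge2\mu$ and $d\ge CR^5\log(R+B)$. For $L$-smooth, $\mu$-strongly convex local functions with $|z^*|\le\rho$, the error $|\hat z-z^*|\ge c\rho\,e^{-CR/\sqrt\kappa}$ is forced.

Thus, in high dimension, sending Hessians or any other messages of polynomial size does not improve the order of the worst-case round complexity of accelerated gradient descent. Section 8 treats networks and streams.

### 1.4 Method

We split a chain into odd and even links, as in [2, 15]. Each scalar coordinate becomes a block, and each link contains a private random transformation. Solving the problem then requires composing these transformations in order.

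The idea of revealing one pointer per round comes from Nisan and Wigderson [16]. We track the Wasserstein distance of the next pointer from uniform, which makes the argument work on a sphere. The other new ingredients are links that encode exponentially large permutations while preserving monotonicity, convexity or the Minty condition. The gating in the Minty construction is in the spirit of the zero-chains of [17]. The upper bounds use classical algorithms.

## 2. Pointer chasing on a group

Let a compact group act transitively by isometries on a compact metric space $(S,\operatorname{dist})$. Let $u$ be the invariant probability measure on $S$. Equip the group with the distance
$$\Delta(g,g')=\int\operatorname{dist}(gv,g'v)\,du(v).$$
Write $\mathcal W$ for the 1-Wasserstein distance, on $S$ or on the group.

Suppose every 1-Lipschitz function $\varphi$ on the group satisfies $\mathbb E e^{t(\varphi-\mathbb E\varphi)}\le e^{\sigma^2t^2/2}$ under Haar measure. Then, by the Bobkov–Götze criterion [18], every probability measure $\nu$ on the group satisfies
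$$\mathcal W(\nu,\mathrm{Haar})\le\sigma\sqrt{2\,\mathrm{KL}(\nu\,\|\,\mathrm{Haar})}.\tag{1}$$

We use two examples.

**Rotations.** The group $SO(n)$, $n\ge3$, acts on the unit sphere with Euclidean distance. Functions on $SO(n)$ that are 1-Lipschitz in Frobenius norm are sub-Gaussian with variance proxy $C/n$ [19, Chapter 5]. Since $\Delta(g,g')\le\|g-g'\|_F/\sqrt n$, we have $\sigma\le C/n$.

**Permutations.** The symmetric group acts on $N$ points with the discrete metric. Here $\Delta$ is the normalized Hamming distance, and Maurey's martingale inequality [20] gives $\sigma\le C/\sqrt N$.

We take the $N$ points to be an **$\omega$-codebook**: unit vectors in $\mathbb R^n$ with $|\langle v,v'\rangle|\le\omega\le1/4$ for $v\ne v'$. Normalized random sign vectors, Hoeffding's inequality and a union bound give such a codebook for $n=\lceil C\omega^{-2}\log N\rceil$.

Fix $v_0\in S$. Draw $g_1,\dots,g_k$ independently from Haar measure and set $v_i=g_iv_{i-1}$. Alice holds the $g_i$ with odd $i$. Bob holds those with even $i$.

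**Lemma 4.** Assume $n\ge Ck\sqrt B$ for rotations, or $N\ge Ck^2B$ for permutations. Run a deterministic two-party $(R,B)$-protocol. Let $R<j\le k$, and let $y\in\mathbb R^n$ be computed by the player who does not hold $g_j$. Then
$$\Pr(|y-v_j|\le1/4)\le1/10.$$

*Proof.* Let $\Pi_t$ be the board after $t$ rounds, with empty messages after round $R$. Define
$$H_i=(\Pi_{i-1},v_1,\dots,v_{i-1}),\qquad \delta_i=\mathbb E\,\mathcal W\big(\operatorname{law}(v_i\mid H_i),u\big).$$

We use the following elementary fact. Suppose the two inputs are independent given $H$, and we reveal a function of $H$ and one player's input. Then the inputs remain conditionally independent, and the conditional law of the other player's input is unchanged. Each $H_i$ arises from a sequence of such revelations, so the inputs are independent given $H_i$.

Clearly $\delta_1=0$. We claim that
$$\delta_{i+1}\le\delta_i+\sigma\sqrt{2B}.\tag{2}$$
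Suppose Alice holds $g_i$; the other case is symmetric. Let $H'$ consist of $H_i$ and Bob's message in round $i$. Put $\nu=\operatorname{law}(g_{i+1}\mid H')$.

Since $v_i$ is a function of $H_i$ and Alice's input,
$$\lambda:=\operatorname{law}(v_i\mid H')=\operatorname{law}(v_i\mid H_i).$$
Passing from $H'$ to $H_{i+1}$ reveals Alice's message and $v_i$. Hence $\operatorname{law}(g_{i+1}\mid H_{i+1})=\nu$.

Write $\nu v$ for the law of $gv$ when $g\sim\nu$, and let $\varphi(v)=\mathcal W(\nu v,u)$. The two identities above give $\delta_{i+1}=\mathbb E\int\varphi\,d\lambda$. The action is isometric, so $\varphi$ is 1-Lipschitz and
$$\int\varphi\,d\lambda\le\mathcal W(\lambda,u)+\int\varphi\,du.$$

If $(g,g')$ couples $\nu$ with Haar measure, then $(gv,g'v)$ couples $\nu v$ with $u$ for every $v$. Therefore $\int\varphi\,du\le\mathcal W(\nu,\mathrm{Haar})$.

Finally, $g_{i+1}$ is independent of $v_1,\dots,v_{i-1}$, and the rest of $H'$ takes at most $2^B$ values. So
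$$\mathbb E\,\mathrm{KL}(\nu\,\|\,\mathrm{Haar})=I(g_{i+1};H')\le B.$$
Inequality (1) and Jensen's inequality prove (2). Thus $\delta_j\le k\sigma\sqrt{2B}\le1/80$ when $C$ is large enough.

For $j>R$, the history $H_j$ contains the whole board. Hence $y$ and $v_j$ are independent given $H_j$. The function
$$f_y(v)=\min\{1,(2-4|v-y|)_+\}$$
is 4-Lipschitz on $S$ and equals 1 when $|v-y|\le1/4$.

Any two points where $f_y>0$ have inner product above $1/2$. Thus $\int f_y\,du\le4/n$ on the sphere, by Chebyshev's inequality, and $\int f_y\,du\le1/N$ on the codebook. Both are at most $1/20$. It follows that $\mathbb Ef_y(v_j)\le1/20+4\delta_j\le1/10$. ∎

**From $M$ nodes to two players.** Choose disjoint sets of nodes $V_{\rm odd},V_{\rm even}$, each of size $M/w$, where $2\le w\le3$. Their inputs will depend only on Alice's and Bob's group elements, respectively. All other nodes get a fixed input. Alice and Bob can then simulate the protocol, and one of them can compute its output.

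Our input distributions do not depend on the protocol. By averaging over the shared randomness, it suffices to treat deterministic protocols.

## 3. Chains

In Sections 3–5, let $k=2R+2$ and write $x=(x_0,\dots,x_k)$ with $x_i\in\mathbb R^n$. On any unused coordinates of $\mathbb R^d$, every local operator acts as $\mu I$. The solution will be
$$z^*=(\alpha_0v_0,\dots,\alpha_kv_k),\qquad\alpha_i=\alpha q^i,\quad \alpha>0,\quad 0<q\le1.\tag{3}$$

**Lemma 5.** Under the hypotheses of Lemma 4, with probability at least $4/5$,
$$|\hat z-z^*|\ge q^{R+2}|z^*|/14.$$

*Proof.* Let $J$ be the set of $j\in\{R+1,\dots,k\}$ for which the output player does not hold $g_j$. Since the $\alpha_j$ are nonincreasing,
$$\sum_{j\in J}\alpha_j^2\ge\frac12\sum_{j=R+2}^{k}\alpha_j^2=\frac{q^{2R+4}}2\sum_{j=0}^R\alpha_j^2\ge\frac{q^{2R+4}}6|z^*|^2.$$
For each $j\in J$, the event $|\hat z_j-\alpha_jv_j|\le\alpha_j/4$ has probability at most $1/10$. By Markov's inequality, with probability at least $4/5$ the indices where it occurs carry at most half the weight $\sum_J\alpha_j^2$. In that case
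$$|\hat z-z^*|^2\ge\frac1{32}\sum_{j\in J}\alpha_j^2\ge \frac{q^{2R+4}|z^*|^2}{192}.\qquad∎$$

For a group element $g$ and $v\in S$, define the linear isometry $T_v:\mathbb R^2\to\mathbb R^{2n}$ by $T_v(s,t)=(sv,t\,gv)$. Let $\zeta=(1,q)/\sqrt{1+q^2}$.

A **link of type $A$**, where $A$ is a $2\times2$ matrix, is a map $\Gamma_g:\mathbb R^{2n}\to\mathbb R^{2n}$ such that
$$\Gamma_g(T_v\zeta)=T_vA\zeta\qquad\text{for all }v\in S.\tag{4}$$

Put $r_i=(\alpha_{i-1}^2+\alpha_i^2)^{1/2}$. Let $\Lambda_i(x)$ equal $r_i\Gamma_{g_i}((x_{i-1},x_i)/r_i)$ in blocks $i-1,i$, and zero elsewhere. Suppose $\ell>0$ and $q$ satisfy
$$\mu/\ell+A_{11}+A_{22}+A_{12}q+A_{21}/q=0.\tag{5}$$

Set $\beta=\ell(A_{11}+A_{12}q)$, and write $[y]_i$ for the vector with $y$ in block $i$ and zero elsewhere. Define
$$F^0(x)=\mu x+\beta[x_k]_k-(\mu+\beta)\alpha[v_0]_0.$$
For $X\in\{\rm odd,even\}$, give each node of $V_X$ the operator
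$$F^0+w\ell\sum_{i\in X}\Lambda_i.\tag{6}$$
Give the remaining nodes $F^0$. Links of the same parity act on disjoint blocks.

The average operator is $F=F^0+\ell\sum_i\Lambda_i$, and $F(z^*)=0$. Indeed, by (4), block 0 of $F(z^*)$ vanishes by the choice of $\beta$. Every other block equals $\ell\alpha_iv_i$ times the left side of (5).

## 4. Proof of Theorem 1

Use rotations, $w=2$ and $n=\lfloor d/(k+1)\rfloor$. The assumption $B\le cd^2/R^4$ gives the hypothesis of Lemma 4. In (a) and (b), choose $\alpha$ so that $|z^*|=\rho$.

**(a)** Let $\Gamma_g$ be the gradient of $(x,y)\mapsto\frac12|y-gx|^2$. Its Jacobian has eigenvalues 0 and 2. It has type $\begin{pmatrix}1&-1\\-1&1\end{pmatrix}$.

For $\ell=(L-\mu)/4$, equation (5) reads $q+1/q=2+4/(\kappa-1)$. It is solved by $q=(\sqrt\kappa-1)/(\sqrt\kappa+1)$.

Modify (6) by giving $2\beta[x_k]_k$ to the odd nodes and no such term to the even nodes. The average is unchanged. Since $k$ is even, no odd link touches block $k$. Also $0\le2\beta\le2\ell$. So all local Hessians lie between $\mu I$ and $(\mu+4\ell)I=LI$. Lemma 5 gives the claim.

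**(b)** Let $\Gamma_g(x,y)=(g^\top y,-gx)$. It has type $\mathsf J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. Take $\ell=(L-\mu)/3$, and let $q\in(0,1)$ solve (5), which reads $1/q-q=\mu/\ell$. Then
$$q\ge(1+\mu/\ell)^{-1}\ge e^{-3/(\kappa-1)}.$$

The operators (6) are $\mu$-strongly monotone and $(\mu+3\ell)$-Lipschitz. They are saddle operators for minimization over even blocks and maximization over odd blocks, because $\Lambda_i$ comes from $(-1)^{i+1}\langle x_i,g_ix_{i-1}\rangle$. Apply Lemma 5.

**(c)** Take $q=1$ in (3), with $|z^*|=G/(3\mu k)$. Give the nodes of $V_X$ the function
$$\frac\mu2|x|^2-\mu\alpha(k+1)\langle v_0,x_0\rangle+2\mu\alpha k\sum_{i\in X}|x_i-g_ix_{i-1}|.$$
The last two terms together have Lipschitz constant at most $\mu\alpha(k+1)+2\mu\alpha k^{3/2}\le3\mu k|z^*|=G$.

At $z^*$, link $i$ of the average has the subgradient $\mu\alpha(k+1-i)(v_{i-1},-v_i)$. These subgradients cancel the gradient of the first two terms, so $z^*$ is the minimizer. By Lemma 5 and strong convexity, the objective error is at least $\frac\mu2(|z^*|/14)^2\ge cG^2/(\mu R^2)$. ∎

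## 5. Nonlinear links

In this section we use permutations of an $\omega$-codebook, with $\omega=1/(6000R^2)$ and $N=\lceil Ck^2B\rceil$. The required dimension is $(k+1)n\le CR^5\log(R+B)$.

For $v\ne v'$ we have $\|T_v^\top T_{v'}\|\le\omega$. If $I\subset S$ has at most $1/\omega$ elements, then $T_I=[T_v]_{v\in I}$ satisfies
$$\|T_I\|^2=\|T_I^\top T_I\|\le1+\omega|I|\le2.\tag{7}$$

### 5.1 Cutting off a monotone operator

Define
$$\chi(x)=\min\{1,(3-|x|)_+\},\qquad h(x)=\min\{(|x|-1)_+,2\}\frac{x}{|x|},\qquad h(0)=0.$$

**Lemma 6.** Let $\Psi$ be monotone with $\Psi(0)=0$.

1. If $\Psi$ is $K$-Lipschitz on $\{|x|\le3\}$, then $\chi\Psi+6Kh$ is monotone, $10K$-Lipschitz and bounded by $15K$. It equals $\Psi$ on $\{|x|\le1\}$.
2. If $\Psi$ is $K$-Lipschitz everywhere, then $(1-\chi)\Psi+6Kh$ is monotone and $10K$-Lipschitz. It vanishes on $\{|x|\le1\}$ and equals $\Psi(x)+12Kx/|x|$ on $\{|x|\ge3\}$.

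*Proof.* Both maps are locally Lipschitz, so it suffices to bound their Jacobians almost everywhere. The Jacobian of $h$ is symmetric, with eigenvalues in $[0,1]$. On the annulus $2<|x|<3$, its eigenvalues are at least $1/2$.

Differentiating the cutoff produces the term $\pm\Psi\nabla\chi^\top$. This term is supported on the annulus and has norm at most $3K$. Hence the symmetric part of each Jacobian is positive semidefinite. Each Jacobian has norm at most $K+3K+6K$. The other assertions follow from the formulas. ∎

### 5.2 A monotone link

**Lemma 7.** For every permutation $g$ of the codebook, there is a link of type $\mathsf J+I/R$ that is monotone, 200-Lipschitz and bounded by 300.

*Proof.* Put $\delta=1/(12R)$. Apply Lemma 6(2) to $\mathsf J$, call the result $\psi_1$, and set $\psi(y)=\delta\psi_1(y/\delta)$. Then $\psi:\mathbb R^2\to\mathbb R^2$ is monotone and 10-Lipschitz. It vanishes for $|y|\le\delta$ and equals $(\mathsf J+I/R)y$ for $|y|=1$.

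Define
$$\Psi(x)=\sum_{v\in S}T_v\psi(T_v^\top x).$$
Each summand is monotone, so $\Psi$ is monotone.

Call $v$ *active* at $x$ if $|T_v^\top x|>\delta$. If $|x|\le3$, fewer than $18/\delta^2$ codewords are active. Otherwise, a set $I$ of exactly $18/\delta^2=2592R^2$ active codewords would give $18<|T_I^\top x|^2\le18$, by (7).

Given two points of norm at most 3, let $I$ be the union of their active sets. Then $|I|\le36/\delta^2\le1/\omega$. At both points, $\Psi$ is the composition of $T_I^\top$, the blockwise map $\psi$, and $T_I$. By (7), $\Psi$ is 20-Lipschitz on $\{|x|\le3\}$.

At the unit vector $T_v\zeta$, only $v$ is active, because $\omega\le\delta$. Thus $\Psi(T_v\zeta)=T_v(\mathsf J+I/R)\zeta$. Applying Lemma 6(1) to $\Psi$ gives the link. ∎

### 5.3 The lower bounds for (SM) and (M)

Use Lemma 7 in (6). Equation (5) reads $1/q-q=\mu/\ell+2/R$. Its root $q\in(0,1)$ satisfies $1/q\le1+\mu/\ell+2/R$. Therefore
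$$q^{R+2}\ge q^{3R}\ge\exp(-6-3\mu R/\ell).\tag{8}$$

Since $0\le\beta\le2\ell$, the local operators are $\mu$-strongly monotone and $(\mu+602\ell)$-Lipschitz. For each parity $X$,
$$\Big|\sum_{i\in X}\Lambda_i(x)\Big|\le300\Big(\sum_{i\in X}r_i^2\Big)^{1/2}\le300|z^*|.$$
Hence $|F_m-F|\le900\ell|z^*|$ everywhere.

**(SM).** Take $\ell=\min\{L/1204,\mu R\}$ and $|z^*|=\min\{\rho,D/(900\mu R)\}$. The instance belongs to the class, and $\mu R/\ell\le1+1204\mu R/L$. Lemma 5 and (8) give the claimed bound.

**(M).** Every $\mu$-strongly monotone $F$ with zero $z^*$ satisfies
$$\sup_{|z-z^*|\le r}\langle F(z),\hat z-z\rangle\ge\frac\mu4\min\{|\hat z-z^*|,r\}^2.\tag{9}$$
To see this, let $e=|\hat z-z^*|$. Take $z$ on the segment from $z^*$ to $\hat z$, at distance $t=\min\{e,r\}/2$ from $z^*$. Then $\langle F(z),\hat z-z\rangle\ge\mu t(e-t)\ge\mu t^2$.

Now take $\ell=\min\{L/1204,D/(900\rho)\}$, $\mu=\ell/R$ and $|z^*|=\rho$. Lemma 5 and (8) force $|\hat z-z^*|\ge c\rho$. By (9) with $r=\rho$, this forces $\operatorname{Gap}(\hat z)\ge c\ell\rho^2/R$. ∎

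### 5.4 Proof of Theorem 3

Let $\epsilon=R^{-2}$, $\ell=L/40$ and
$$A=\begin{pmatrix}1+\epsilon&-1\\-1&1+\epsilon\end{pmatrix},$$
so that $\epsilon I\preceq A\preceq3I$. Let $q=e^{-t}$, with $t>0$, solve (5). Then
$$t^2\le2\cosh t-2=40/\kappa+2/R^2,$$
and hence $q^{R+2}\ge ce^{-CR/\sqrt\kappa}$.

Put $y=A\zeta$ and $m(x)=\max_{v\in S}\langle T_vy,x\rangle$. Let $\Gamma_g$ be the gradient of the Moreau envelope
$$x\mapsto\min_{x'}\{m(x')+3|x-x'|^2\}.$$
This envelope is convex and 6-smooth.

At $x'=T_v(\zeta-y/6)$, the term of $m$ indexed by $v$ equals
$$\zeta^\top A\zeta-|A\zeta|^2/6\ge\tfrac12\zeta^\top A\zeta\ge\epsilon/2.$$
Every other term is at most $\omega|y||\zeta-y/6|\le3\omega<\epsilon/2$. So $T_vy\in\partial m(x')$. Since $T_v\zeta=x'+T_vy/6$, the point $x'$ attains the minimum at $x=T_v\zeta$. Thus $\Gamma_g(T_v\zeta)=T_vy$, which is (4).

We have $0\le\beta\le2\ell$. The operators (6) are therefore gradients of $\mu$-strongly convex functions with smoothness at most $\mu+2\ell+18\ell\le L$. Apply Lemma 5 with $|z^*|=\rho$. ∎

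## 6. The Minty lower bound

The Minty inequality must hold at every point, although neither player knows $z^*$. A player who follows an incorrect pointer will push in an incorrect direction. We let the player who sees the first inconsistency compensate for these pushes.

Take $k=R+2$ and permutations of a $\frac14$-codebook of size $N=\lceil Ck^2B\rceil$. Write $x=(x_1,\dots,x_k)$ and $x^*=(v_1,\dots,v_k)$. The required dimension is $kn\le CR\log(R+B)$.

Given $x$, let $p_i$ be a codeword nearest to $x_i$, and put $p_0=v_0$. Define
$$s_i=|x_i-p_i|,\qquad\theta_i=\Big(1-4\big(\textstyle\sum_{j=1}^{i}s_j^2\big)^{1/2}\Big)_+,\qquad\theta_0=1.$$
For $X\in\{\rm odd,even\}$, let $b_X$ be the first $i\in X$ with $p_i\ne g_ip_{i-1}$. Set $b_X=\infty$ if there is none.

With $\operatorname{clip}(y)=y/\max\{1,|y|\}$, define block $i$ of $\Phi^X(x)$ by
$$\Phi^X_i=\mathbf 1_{\{i\in X,\ i\le b_X\}}\theta_{i-1}\operatorname{clip}(x_i-g_ip_{i-1})+20\cdot\mathbf 1_{\{i=b_X\}}\theta_ip_i+4\cdot\mathbf 1_{\{i>b_X\}}\theta_is_ip_i.\tag{10}$$
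This map uses only the permutations of parity $X$. Put $\Phi=\Phi^{\rm odd}+\Phi^{\rm even}$.

**Lemma 8.**

1. Each $\Phi^X$ is well defined, bounded by 50 and 300-Lipschitz.
2. $\Phi(x^*)=0$, and $\langle\Phi(x),x-x^*\rangle\ge0$ for all $x$.
3. If $|x-x^*|>1/8$, then $|\Phi(x)|\ge1/16$.

*Proof of 1.* The numbers $s_i,\theta_i$ do not depend on how ties are broken. If $\theta_i>0$, then $s_1,\dots,s_i<1/4$, so $p_1,\dots,p_i$ are unique. The first term of (10) uses only $p_0,\dots,p_{i-1}$ and has the factor $\theta_{i-1}$. The other terms use only $p_0,\dots,p_i$ and have the factor $\theta_i$. So $\Phi^X$ is well defined.

Now freeze the sequence $p$, and regard (10), with $s_i=|x_i-p_i|$, as a function on the whole space. Apart from its numerical coefficient, each of the three terms has the form $(\vartheta_i(x)y_i(x))_i$. Here each $\vartheta_i\in[0,1]$ is 4-Lipschitz, the map $y$ is 1-Lipschitz, and
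$$\sum_{i:\ \vartheta_i(x)>0}|y_i(x)|^2\le3.$$
For the first term, indices with $i<b_X$ and $\theta_i>0$ contribute at most $1/16$ in total. At most two other indices contribute: $b_X$, and the first index with $\theta_i=0$. For the second and third terms, the sum is at most 1 and $1/16$.

If $\vartheta_i(x)\ge\vartheta_i(x')$, write the difference in block $i$ as
$$(\vartheta_i(x)-\vartheta_i(x'))\,y_i(x)+\vartheta_i(x')\,(y_i(x)-y_i(x')).$$
Use the symmetric expression otherwise. This shows that each term is $(1+4\sqrt6)$-Lipschitz. Each is also bounded by $\sqrt3$. The coefficients sum to 25, which gives the stated constants for frozen $p$.

Finally, the finitely many closed convex Voronoi cells of the sequences $p$ cover the space. On each cell, $\Phi^X$ agrees with the corresponding frozen map. Splitting a segment among these cells gives the global Lipschitz bound.

*Proof of 2.* The equality $\Phi(x^*)=0$ is immediate. Put $e_i=x_i-v_i$. We use two estimates.

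- For every codeword $v$, we have $\langle\operatorname{clip}(x_i-v),e_i\rangle\ge-2\min\{1,|x_i-v|\}$. This product is nonnegative if $v=v_i$.
- If $\theta_i>0$, then $\langle p_i,e_i\rangle\ge1-\langle p_i,v_i\rangle-s_i$. This is at least $1/2$ if $p_i\ne v_i$, and at least $-s_i\ge-1/4$ otherwise.

Let $b=\min\{b_{\rm odd},b_{\rm even}\}$. It is the first index with $p_i\ne v_i$. For $i\le b$ we have $g_ip_{i-1}=v_i$, so
$$\langle\Phi_i,e_i\rangle\ge\theta_{i-1}|e_i|\min\{1,|e_i|\}+10\,\theta_i\mathbf 1_{\{i=b\}}.\tag{11}$$
If $b=\infty$, we are done.

Otherwise, say $b=b_X$, and let $Y$ be the other parity. For $i>b$, only the third term of $\Phi^X_i$ is present. In the first term of $\Phi_i^Y$, split $\theta_{i-1}=(\theta_{i-1}-\theta_i)+\theta_i$. Since the $\theta_i$ are nonincreasing, the contributions to $\sum_{i>b}\langle\Phi_i,e_i\rangle$ are bounded as follows.

- The parts with factor $\theta_{i-1}-\theta_i$ contribute at least $-2\theta_b$, by telescoping.
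- At $i=b_Y$, the rest of the first term of $\Phi^Y$ contributes at least $-2\theta_b$. Its second term contributes at least $-5\theta_b$.
- For $i\in Y$ with $b<i<b_Y$, we have $g_ip_{i-1}=p_i$. The rest of the first term contributes at least 0 if $p_i=v_i$, and at least $-2\theta_is_i$ otherwise.
- At every $i>b$ with $p_i\ne v_i$, the third term of $\Phi^X$ contributes at least $2\theta_is_i$. This cancels the preceding loss. The third term of $\Phi^Y$ contributes at least 0 there.
- At the indices $i>b$ with $p_i=v_i$, the two third terms together contribute at least $-8\sum_{i>b}\theta_is_i^2\ge-\theta_b/2$.

Adding (11) gives
$$\langle\Phi(x),x-x^*\rangle\ge(10-2-2-5-\tfrac12)\theta_b\ge0.$$

*Proof of 3.* Let $j$ be the first index with $\sum_{i\le j}|e_i|^2>1/64$. For $i<j$ we have $|e_i|\le1/8$, and so $p_i=v_i$. Hence $j\le b$, and $\theta_{i-1}\ge1/2$ for all $i\le j$. By (11), $|\Phi_i|\ge\frac12\min\{1,|e_i|\}$ for these $i$. Summing squares gives $|\Phi(x)|\ge1/16$. ∎

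To finish, put $a=\min\{D,L\rho/\sqrt k\}/900$. Give the nodes of $V_X$ the operator $z\mapsto wa\,\Phi^X(\sqrt k\,z/\rho)$. Use zero on the other nodes and on unused coordinates. By Lemma 8, this instance belongs to the Minty class, with $z^*=\rho x^*/\sqrt k$.

Apply Lemma 4 to the index $j\in\{R+1,R+2\}$ that the output player does not hold. With probability at least $9/10$, we have $|\sqrt k\,\hat z/\rho-x^*|>1/4$. Then $|F(\hat z)|\ge a/16$. This completes the lower bounds of Theorem 2. ∎

## 7. The upper bounds in Theorem 2

**Extragradient [21, 22].** Set $\gamma=1/(2L)$, $y=x-\gamma F(x)$ and $x^+=x-\gamma F(y)$. One iteration takes two rounds. Expanding the square and using the Lipschitz bound gives, for every $z$,
$$|x^+-z|^2\le|x-z|^2-2\gamma\langle F(y),y-z\rangle-\tfrac34|y-x|^2.$$
This has three consequences.

- In class (SM), each iteration multiplies $|x-z^*|^2$ by at most $1-\mu/(2L)$.
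- In class (M), after $T$ iterations from 0, the average of the points $y$ has gap at most $4L\rho^2/T$.
- In the Minty class, the best of the first $T$ iterates from 0 has $|F(x)|\le CL\rho/\sqrt T$.

For $R=1$, the output 0 satisfies bounds of the same orders.

**Small $D$ in the Minty class.** The output node $m$ picks a point with $|F_m(\hat z)|\le D$. Such a point exists, since $z^*$ is one. Then $|F(\hat z)|\le2D$.

**Small $D$ in class (M).** We use Spingarn's method [23]. Equip $(\mathbb R^d)^M$ with the averaged inner product, and identify $\mathbb R^d$ with its diagonal. Let $P$ be the projection onto the diagonal, $Q=I-P$, and $\mathbf F(x)=(F_m(x_m))_m$.

Start from $s^0\in\mathbb R^d$ and iterate
$$x^t=(I+\gamma\mathbf F)^{-1}s^t,\qquad s^{t+1}=Px^t+Q(s^t-x^t).$$
Each iteration takes one round, in which node $m$ posts $x_m^t$.

For $z\in\mathbb R^d$, set $\bar s=z+\gamma Q\mathbf F(z)$. Using $s^t=x^t+\gamma\mathbf F(x^t)$ and the orthogonality of $P$ and $Q$, we obtain
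$$\langle s^t-s^{t+1},s^{t+1}-\bar s\rangle=\gamma\langle\mathbf F(x^t)-\mathbf F(z),x^t-z\rangle+\gamma\langle F(z),Px^t-z\rangle.$$
The first term on the right is nonnegative. The left side is at most $\frac12(|s^t-\bar s|^2-|s^{t+1}-\bar s|^2)$. Also $|s^0-\bar s|^2\le|s^0-z|^2+\gamma^2D^2$.

Take $\gamma=2r/D$ and $\hat z=\frac1T\sum_{t<T}Px^t$. Summing over $t$ gives
$$\sup_{|z-s^0|\le2r}\langle F(z),\hat z-z\rangle\le\frac{2rD}T.\tag{12}$$
With $s^0=0$, $r=\rho$ and $T=R$, this is the required bound.

**Small $D$ in class (SM).** One node first posts the zero of its own operator. This point is within $D/\mu$ of $z^*$.

Suppose $|s^0-z^*|\le r$. By (9) and (12), $T\ge32D/(\mu r)$ rounds give $|\hat z-z^*|\le r/2$. Starting from $r=D/\mu$, successive halvings cost $32,64,128,\dots$ rounds. Thus $\lceil R/2\rceil$ rounds reach distance $CD/(\mu R)$.

If $\rho$ is smaller than this bound, use the origin instead. Spend the remaining rounds on extragradient. This gives the (SM) rate.

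**Precision.** In both methods, each step is an $O(1)$-Lipschitz function of the preceding iterates. Rounding the posted vectors to $b$ bits per coordinate therefore perturbs the iterates by at most $C^R2^{-b}\rho$ times a polynomial in $d$ and the parameter ratios. Hence $b=\tilde O(R)$ preserves all the bounds, and $\tilde O(MdR^2)$ bits suffice. ∎

## 8. Networks and streams

In the network model of [1], nodes communicate only with their current neighbours. Each block of $\tau$ mixing matrices, drawn independently of earlier blocks, contracts the expected squared consensus error by a factor $1-p$. We allow arbitrary messages on the edges, with $B$ bits in total.

**Corollary 9.** Let $\tau\ge1$ and $0<p\le1/3$. There is a deterministic $(\tau,p)$-network on which every $K$-step protocol obeys the lower bounds of Theorems 2 and 3 with $R=\lceil6pK/\tau\rceil$.

Conversely, on every $(\tau,p)$-network, $R$ board rounds can be simulated with probability $1-\eta$ in $O\big(\frac{\tau R}p\log\frac{MR}\eta\big)$ steps.

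*Proof.* We use a rotating star, as in [4]. Put $m_0=\lfloor1/(3p)\rfloor$ and $M=3m_0$. Split the nodes equally into $V_{\rm odd}$, $V_{\rm even}$ and $V_0$.

At every $\tau$-th step the graph is a star, whose centre cycles through $V_0$. At other steps there are no edges. If $\mathcal L$ is the Laplacian of a star, the mixing matrix $I-\mathcal L/M$ contracts squared consensus error by $(1-1/M)^2\le1-p$.

Call one cycle of centres an *epoch*. Before its turn in an epoch, a centre hears only from earlier centres. By induction, the messages sent by centres during their turns depend only on the states of $V_0$ at the start of the epoch. Those states are determined by the messages that $V_{\rm odd}$ and $V_{\rm even}$ sent in earlier epochs.

So Alice and Bob can simulate an epoch in one round, by posting all the messages that their nodes send during it. There are $\lceil K/(\tau m_0)\rceil\le\lceil6pK/\tau\rceil$ epochs.

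For the converse, the product of $t$ blocks of mixing matrices has expected squared Frobenius distance at most $Me^{-pt}$ from $\mathbf1\mathbf1^\top/M$. By Markov's inequality, all its entries are positive except with probability at most $M^3e^{-pt}$. In that event, forwarding messages delivers every node's message to every other node. Take $t=\lceil p^{-1}\log(M^3R/\eta)\rceil$ and use a union bound over the rounds. ∎

Thus Theorem 2 with $R\approx pK/\tau$ gives the worst-case rates over these networks, up to a logarithmic factor in $R$.

**Corollary 10.** Consider an algorithm for $\min_z|Hz-y|^2$ that makes $P$ passes over the rows of $(H,y)$ and keeps $s\ge1$ bits between rows. Suppose $s\le cd^2/P^5$. For every $\kappa>1$, there is an instance with $2d$ rows, $z^*\ne0$ and $\operatorname{cond}(H^\top H)\le\kappa$ on which, with probability at least $4/5$,
$$|\hat z-z^*|\ge\frac{|z^*|}{14}\left(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\right)^{2P+2}.$$

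*Proof.* Up to an additive constant, each of the two quadratics in Theorem 1(a) is a sum of $d$ squares of affine functions. Stream Alice's rows and then Bob's. Passing the memory between the players gives a $(2P,2Ps)$-protocol. ∎

## 9. Scope

The lower bounds need a dimension polynomial in $R$, and I have not optimized the exponents. They apply to stochastic local oracles, since a node that knows its operator can simulate such an oracle. They do not determine the joint trade-off between rounds and samples.

Paper [1] assumes monotonicity only of the average $F$. Our lower bounds apply to that larger class, and extragradient matches them there when $D\ge L\rho$. For smaller $D$, our matching upper bounds in (SM) and (M) use monotonicity of each $F_m$.
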